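\documentclass[a4paper,reqno]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\def\C{{\mathbb{C}}}
\def\Q{{\mathbb{Q}}}
\def\R{{\mathbb{R}}}
\def\V{{\mathbb{V}}}
\def\Hc{{\mathcal{H}}}
\def\Nc{{\mathcal{N}}}
\def\Oc{{\mathcal{O}}}
\def\Rc{{\mathcal{R}}}
\def\X{{\mathcal{X}}}
\def\Y{{\mathcal{Y}}}
\def\Kb{{\overline{K}}}
\def\del{\partial}
\def\Griff{{\mathrm{Griff}}}
\def\Hdg{{\mathrm{Hdg}}}
\def\NL{{\mathrm{NL}}}
\def\SO{{\mathrm{SO}}}

\begin{document}
\title{On the size of the Griffiths group of a Calabi--Yau threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
In this paper, we show that the Griffiths group of a very general Calabi--Yau threefold with at least two moduli is not generated by the curves lying on surfaces of bounded degree, even up to a subgroup of finite rank.
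We also show that the curves of degree at most $d$ generate, modulo algebraic equivalence, a group whose rank grows faster than every power of $d$.
The proofs study the divisors in the moduli space along which cycles branch, by means of o-minimality and the Ax--Schanuel theorem.
\end{abstract}
\maketitle

\section{Introduction}
The Griffiths group of a smooth projective threefold $X$ consists of the homologically trivial 1-cycles on $X$ modulo algebraic equivalence.
It is countable, but when $H^{3,0}(X)\neq 0$ very little is known about how it can be generated.
We use rational coefficients throughout: $A_1(X)$ is the $\Q$-vector space of 1-cycles modulo algebraic equivalence, and $\Griff(X)\subset A_1(X)$ is the homologically trivial part.
We are concerned with \textit{Calabi--Yau threefolds}, by which we mean smooth connected projective threefolds with $K_X\simeq\Oc_X$ and $H^1(X,\Oc_X)=0$.

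For a very general\footnote{A property holds for very general points if it fails only on a countable union of proper analytic subsets.} quintic threefold, Griffiths (\cite{Gri69}) proved that $\Griff(X)\neq0$, and Clemens (\cite{Cle83}) proved that it has infinite dimension.
Voisin (\cite{Voi00}) extended the latter result to a very general deformation of any non-rigid Calabi--Yau threefold.
Her cycles come from a single sufficiently ample linear system: some of its members carry extra divisor classes, and she pushes these classes forward to $X$.
The same construction produces all integral homology classes of degree 2 (\cite{Voi06}), and it has been adapted to Fano varieties of Calabi--Yau type (\cite{AC94}, \cite{FIK12}).

In this paper, we take up two questions which Voisin's theorem leaves open.
Can a bounded family of surfaces account for the whole Griffiths group, as it does for homology?
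And how quickly do new classes appear when the degree of the curves increases?
To make them precise, we measure degrees by an ample line bundle $L$.
Let $\Sigma_d(X)\subset A_1(X)$ be the span of all curves lying on an integral surface of degree $\le d$, and let $r_X(d)$ be the dimension of the span of all curves of degree $\le d$.
Our result is as follows.

\begin{thm}[Theorem \ref{mainthm}]\label{introthm}
Let $\X\to B$ be a smooth projective family of Calabi--Yau threefolds over a smooth connected complex variety, with a relatively ample line bundle $L$.
Suppose that the Kodaira--Spencer map has rank $\ge2$ at some point.
Then a very general fiber $X$ has the following properties.
\begin{enumerate}
\item For every $d$, the image of $\Griff(X)$ in $A_1(X)/\Sigma_d(X)$ has infinite dimension.
\item For every $m$, we have $r_X(d)/d^m\to\infty$ as $d\to\infty$.
\end{enumerate}
\end{thm}

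Since Calabi--Yau threefolds are unobstructed, the theorem applies to a very general deformation of any Calabi--Yau threefold with $h^{2,1}\ge2$, for instance to the quintic.
In (1), the surfaces may be singular and the curves on them have arbitrary degree; by Voisin's theorem, $\Sigma_d(X)$ itself has infinite dimension for large $d$.
By (2), the number of connected components of the Chow variety of curves of degree $\le d$ on $X$ is not polynomially bounded.
To our knowledge, neither question has been treated before for any Calabi--Yau threefold.
Our argument does not reach the case $h^{2,1}\le1$.

For the proof, we may assume that $B$ is a surface.
A cycle on the geometric generic fiber is a multivalued object on $B$, and its class branches along finitely many curves.
A class which branches along a new curve is a new class; this is the way Nori (\cite{Nor89}) separates cycles on abelian threefolds.
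The difficulty is that $\Sigma_d$ already has infinitely many branch curves, which we cannot list.
We get around this by comparing the \textit{jets} of branch curves, and the comparison has two halves.

The first half is an upper bound.
Using the definability of period maps (\cite{BKT20}), we show that the $k$-jets of all branch curves of $\Sigma_d$ lie in a closed set whose dimension is bounded independently of $k$.

The second half is a lower bound.
A real vanishing class $\lambda$ on a surface in $|nL|$ has a local Noether--Lefschetz locus, which is algebraic when $\lambda$ is rational.
Passing between real and rational classes in this way goes back to Green (\cite{CHM88}, Section 5).
We find an open set of $\lambda$ for which this locus is a covering of $B$ with equation
\begin{equation*}
u^e=w-g_\lambda(z)\qquad(e\ge2),
\end{equation*}
and we show that the branch curve $w=g_\lambda(z)$ locally determines $\lambda$ up to a scalar.
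Hence these curves depend on roughly $n^3L^3$ parameters.
The transversality statements needed here are deduced from the Ax--Schanuel theorem of \cite{BCFN21}.
The use of Ax--Schanuel theorems for producing Hodge loci is due to \cite{BKU24}, \cite{ES22} and \cite{KU23}.

The paper is organized in the following way.
Section 2 collects general facts on cycles in families.
Section 3 contains the upper bound.
In Section 4, we describe the cycles attached to vanishing classes and state the main theorem.
In Section 5, we study their branch curves and finish the proof.

\section{Preliminaries}
\subsection{One-cycles in families}\label{families}
By spreading out and specializing, one sees that $A_1$, $\Griff$, $\Sigma_d$ and $r_X(d)$ do not change under extensions of algebraically closed ground fields.
Let $\X\to B$ be as in Theorem \ref{introthm}, put $K=\C(B)$, and let $X_\Kb$ be the geometric generic fiber.
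The family is defined over a countable algebraically closed field $k_0\subset\C$.
If $b\in B$ lies on no proper subvariety defined over $k_0$, then $X_b$ and $X_\Kb$ are both base changes of the geometric generic fiber over $k_0$.
Thus we may pass freely between $X_\Kb$ and very general fibers.
For the same reason, the class of a relative 1-cycle is zero (resp. non-zero) on very general fibers if it is zero (resp. non-zero) on the geometric generic fiber.

\begin{lem}\label{surfacebase}
It suffices to prove Theorem \ref{introthm} when $B$ is a quasi-projective surface and the Kodaira--Spencer map is injective everywhere.
\end{lem}
\begin{proof}
Put $l=\dim B-2$.
Taking general linear combinations of \'etale coordinates, we find $f_1,\dots,f_l\in k_0(B)$ such that, at the generic point, $\bigcap_i\ker df_i$ is a plane on which the Kodaira--Spencer map is injective.
Then the geometric generic fiber over $k_0$ is also the geometric generic fiber of a family over a surface defined over $\overline{k_0(f_1,\dots,f_l)}$, and this family has generically injective Kodaira--Spencer map.
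We embed this field in $\C$ and shrink the surface.
\end{proof}

\textit{From now on, $\X\to B$ is as in Lemma \ref{surfacebase}.}

We will detect non-zero classes by the following simple part of the Abel--Jacobi map.
Let $\Omega$ be a holomorphic 3-form on a fiber $X$, and let $Z$ be a 1-cycle which bounds a rational 3-chain $\Gamma$.
Then
\begin{equation}\label{AJ}
[Z]=0\text{ in }A_1(X)\quad\Longrightarrow\quad\int_\Gamma\Omega=\int_\gamma\Omega\ \text{ for some }\gamma\in H_3(X,\Q).
\end{equation}
Indeed, an algebraically trivial cycle bounds a chain supported on an algebraic surface, and the integral of $\Omega$ over such a chain is zero.

\subsection{Branch curves}
The group $\mathrm{Gal}(\Kb/K)$ acts linearly on $A_1(X_\Kb)$.

\begin{defn}
An irreducible curve $D\subset B$ is a \textit{branch curve} of $\alpha\in A_1(X_\Kb)$ if $\alpha$ is moved by some inertia group above $D$.
\end{defn}

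A branch curve of a linear combination is a branch curve of one of its terms.
Every $\alpha$ is the generic fiber of a relative 1-cycle $Z$ on $\X\times_BB'$, where $q:B'\to B^\circ$ is a connected finite \'etale covering of a dense Zariski open subset of $B$.
We call $(q,Z)$ a \textit{spread} of $\alpha$.
The branch curves of $\alpha$ lie in $B\setminus B^\circ$, so there are finitely many of them.

\begin{lem}\label{criterion}
Let $(q,Z)$ be a spread of $\alpha$ and let $D\subset B\setminus B^\circ$ be an irreducible curve.
Let $O\subset B$ be a bidisc such that $O\setminus B^\circ=O\cap D$ is a coordinate axis.
Then $D$ is not a branch curve of $\alpha$ if and only if the following holds for very general $b\in O\setminus D$: if $v,v'\in q^{-1}(b)$ are joined by a path in $q^{-1}(O\setminus D)$, then $[Z_v]=[Z_{v'}]$ in $A_1(X_b)$.
\end{lem}
\begin{proof}
Neither condition changes if we replace $q$ by its Galois closure.
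For a Galois covering, the inertia groups above $D$ are the stabilizers of the connected components of $q^{-1}(O\setminus D)$.
Now apply Section \ref{families} to the cycles $Z-\tau^*Z$, where $\tau$ runs over these stabilizers.
\end{proof}

\subsection{Loci of Hodge classes}\label{hdg}
Let $T$ be a smooth quasi-projective variety over $B$, not necessarily connected.
Let $\Y\to T$ be a smooth projective family of surfaces with a $B$-morphism $\Y\to\X$.
The pairs $(t,\lambda)$ with $\lambda\in H^2(Y_t,\Q)\cap F^1$ form a closed analytic subset $\Hdg(T)$ of the \'etal\'e space of the local system $\{H^2(Y_t,\Q)\}_{t\in T}$.
By the Lefschetz $(1,1)$-theorem, $\lambda$ is the class of a $\Q$-divisor on $Y_t$, which is unique up to algebraic equivalence.
Its push-forward is denoted by
\begin{equation*}
c(t,\lambda)\in A_1(X_b),
\end{equation*}
where $b$ is the image of $t$.

\begin{lem}\label{hdglem}
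\begin{enumerate}
\item The class $c(t,\lambda)$ is locally constant on each fiber of $\Hdg(T)\to B$.
\item Let $\Hc$ be a 2-dimensional irreducible component of $\Hdg(T)$ whose image in $B$ contains an open set.
Then there are a connected finite \'etale covering $q:B'\to B^\circ$, a $B$-morphism $B'\to T$ and a relative $\Q$-divisor on $\Y\times_TB'$ whose classes define a surjection $h:B'\to\Hc|_{B^\circ}$.
\end{enumerate}
\end{lem}
\begin{proof}
Each $\lambda$ is a rational multiple of a difference of two effective divisors.
Hence the relative Hilbert schemes provide countably many irreducible varieties $H_i$, proper over $T$ and carrying relative $\Q$-divisors, whose images cover $\Hdg(T)$.
These images are closed analytic subsets.

The class $c$ is constant on the image of each connected component of $(H_i)_b$.
By Baire's theorem, each irreducible component of $\Hdg(T)_b$ lies in one such image.
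This proves (1).

In the same way, $\Hc$ is the image of some $H_i$.
The image of $H_i$ in $T$ is a surface, and we choose a closed irreducible surface in $H_i$ mapping onto it.
This surface maps onto $\Hc$ and is generically finite over $B$.
We obtain $B'$ by restricting it to a suitable $B^\circ$.
\end{proof}

\subsection{The Ax--Schanuel theorem}
We use the following theorem of Bl\'azquez-Sanz, Casale, Freitag and Nagloo.

\begin{thm}[\cite{BCFN21}, Theorem A]\label{AS}
Let $G$ be a semisimple complex algebraic group, and let $P\to S$ be a principal $G$-bundle over a smooth irreducible variety, with an algebraic flat connection whose differential Galois group is $G$.
Let $\widehat A$ be an irreducible analytic set contained in a horizontal leaf.
If the Zariski closure of $\widehat A$ has dimension $<\dim\widehat A+\dim G$, then the image of $\widehat A$ in $S$ lies in an irreducible subvariety over which the differential Galois group is a proper subgroup of $G$.
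\end{thm}

All we need to know about the differential Galois group is that it is an algebraic group containing the monodromy group.

\section{Cycles on surfaces of bounded degree}
In this section, we bound the jets of the branch curves of $\Sigma_d(X_\Kb)$.
The word \textit{definable} refers to the o-minimal structure $\R_{\mathrm{an},\exp}$ (\cite{DM94}), and the dimension of a definable set is its real dimension.

A \textit{coordinate bidisc} is a semialgebraic open set $\Delta\subset B$ which is identified with a bidisc in $\C^2$ by algebraic local coordinates $(z,w)$.
A \textit{graph} is a curve in $\Delta$ of the form $w=g(z)$, with $g$ holomorphic on a disc.
Its $k$-jet at $z_0$ is
\begin{equation*}
\bigl(z_0,g(z_0),g'(z_0),\dots,g^{(k)}(z_0)\bigr)\in J^k=\Delta\times\C^k.
\end{equation*}

\begin{prop}\label{upper}
For each $d$, there is an integer $\kappa$ with the following property.
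For every coordinate bidisc $\Delta$ and every $k\ge1$, there is a closed definable set $E\subset J^k$ of dimension $\le\kappa$ which contains all $k$-jets of all graphs lying on branch curves of elements of $\Sigma_d(X_\Kb)$.
\end{prop}

In Section 3.1, we confine the branch curves to a definable family of real submanifolds.
In Section 3.2, we pass to jets.

\subsection{Walls}
The integral surfaces of degree $\le d$ in $X_\Kb$ are parametrized by a $K$-scheme of finite type.
By resolution of singularities and noetherian induction, we obtain $\Y\to T$ as in Section \ref{hdg} such that each of these surfaces is the image of $Y_t$ for some $\Kb$-point $t$ of $T$.
A curve on the image of $Y_t$ is dominated by a curve on $Y_t$.
Therefore $\Sigma_d(X_\Kb)$ is spanned by push-forwards of divisors on such $Y_t$, which we call \textit{generators}.

We cover $T$ by finitely many connected definable open sets $T_j$ such that the local system $\{H^2(Y_t,\Q)\}$ has a trivialization $\Q^{r_j}$ on $T_j$, in which the Hodge filtration is a definable function of $t$.
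Such a covering is given by products of sectors and discs in a normal crossing compactification of $T$; the definability is a consequence of the nilpotent orbit theorem (see \cite{BKT20}, Section 4).
We put $\kappa=3+\max_jr_j$.

Fix $\Delta$, and consider the continuous definable maps
\begin{equation}\label{defmap}
Z_j=\{(\lambda,t)\in\R^{r_j}\times T_j|_\Delta:\lambda\in F^1_t\}\longrightarrow\R^{r_j}\times\Delta.
\end{equation}
Each connected component of each $T_j\cap T_i$ cuts out a definable subset of $Z_j$, and there are finitely many of these subsets.
By Hardt's theorem and $C^1$ cell decomposition (\cite{Dri98}, Chapter 9, (1.7) and Chapter 7, (3.2)), we can partition $\R^{r_j}\times\Delta$ into finitely many $C^1$ cells so that, over each cell, (\ref{defmap}) has a topological trivialization respecting these subsets.
The non-empty slices of the cells at $\lambda\in\R^{r_j}$ are $C^1$ submanifolds of $\Delta$.
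Those which are not open are called the \textit{walls} of $(j,\lambda)$.
They have dimension $\le3$.

\begin{lem}\label{walls}
Let $D$ be a branch curve of an element of $\Sigma_d(X_\Kb)$.
Then, with finitely many exceptions, each point of $D\cap\Delta$ lies on a wall of some $(j,\lambda)$ with $\lambda\in\Q^{r_j}$.
\end{lem}
\begin{proof}
The curve $D$ is a branch curve of a generator $\alpha$.
We take a spread $(q,Z)$ of $\alpha$ given by a $B$-morphism $B'\to T$ and a relative divisor on $\Y\times_TB'$.
Its classes define a continuous map $h:B'\to\Hdg(T)$ with $[Z_v]=c(h(v))$.

For $\lambda\in\Q^{r_j}$, the slice $Z_{j,\lambda}$ of $Z_j$ is an open subset of $\Hdg(T)$.
The inverse image of $T_j$ in $B'$ is definable, so it has finitely many connected components, and the class of the divisor has constant coordinates on each of them.
Hence there is a finite set $I$ of pairs $(j,\lambda)$ with rational $\lambda$ such that $h(B'|_\Delta)$ lies in
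\begin{equation*}
Z_I=\bigcup_{(j,\lambda)\in I}Z_{j,\lambda}.
\end{equation*}

Let $b_0\in D\cap\Delta$ be a smooth point of $B\setminus B^\circ$, and suppose that it lies on no wall of a pair in $I$.
Take a small bidisc $O$ around $b_0$ as in Lemma \ref{criterion}.
For pairs in $I$, the sets $Z_{j,\lambda}$ are trivial over $O$.
So are the intersections $Z_{j,\lambda}\cap Z_{i,\mu}$, because such an intersection is the part of $Z_{j,\lambda}$ above those components of $T_j\cap T_i$ on which the change of trivialization sends $\lambda$ to $\mu$.
Thus, for each of these sets and each $b\in O$, the inclusion of the fiber over $b$ in the part over $O$ is bijective on path components.
The path components of a space are computed from those of the members of an open covering and of their pairwise intersections.
It follows that $(Z_I)_b\subset Z_I|_O$ is also bijective on path components.

Now let $v,v'\in q^{-1}(b)$ be joined by a path in $q^{-1}(O\setminus D)$.
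Then $h(v)$ and $h(v')$ are joined in $Z_I|_O$, hence in $(Z_I)_b$.
By Lemma \ref{hdglem} (1), $[Z_v]=[Z_{v'}]$.
By Lemma \ref{criterion}, $D$ is not a branch curve of $\alpha$, which is a contradiction.
\end{proof}

\subsection{Jets of branch curves}
Let $M\subset\Delta$ be a $C^1$ submanifold and let $b=(z_0,w_0)\in M$.
We say that a polynomial $f$ of degree $\le k$ \textit{osculates $M$ at $b$} if $f(z_0)=w_0$ and the distance from $(z,f(z))$ to $M$ is $o(|z-z_0|^k)$ as $z\to z_0$.

\begin{lem}\label{osculate}
If $\dim M\le3$, at most one polynomial of degree $\le k$ osculates $M$ at $b$.
\end{lem}
\begin{proof}
Choose a real $C^1$ function $\psi$ near $b$ which vanishes on $M$ and satisfies $d\psi(b)\neq0$.
If $f$ osculates $M$, then $\psi(z,f(z))=o(|z-z_0|^k)$.
In particular $\psi_z(b)+\psi_w(b)f'(z_0)=0$, where $\psi_z,\psi_w$ are the complex derivatives, and so $\psi_w(b)\neq0$.
Suppose that $f_1\neq f_2$ both osculate, and let $a(z-z_0)^l$ be the lowest term of $f_2-f_1$.
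Then $1\le l\le k$ and
\begin{equation*}
\psi(z,f_2(z))-\psi(z,f_1(z))=2\,\mathrm{Re}\bigl(\psi_w(b)\,a\,(z-z_0)^l\bigr)+o(|z-z_0|^l).
\end{equation*}
The right-hand side is not $o(|z-z_0|^k)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
Consider the tuples $(j,\lambda,M,b,f)$, where $\lambda\in\R^{r_j}$, $M$ is a wall of $(j,\lambda)$ and $f$ osculates $M$ at $b$.
They form a definable set, whose dimension is $\le\kappa$ by Lemma \ref{osculate}.
Let $E\subset J^k$ be the closure of the set of $k$-jets of these $f$ at these $b$.
Taking images and closures does not increase the dimension of a definable set (\cite{Dri98}, Chapter 4), so $\dim E\le\kappa$.

Let $C$ be a graph lying on a branch curve of an element of $\Sigma_d(X_\Kb)$.
By Lemma \ref{walls}, $C$ is covered by a finite set and countably many walls.
Since walls are locally closed, Baire's theorem shows that $C$ has a dense set of points near which it is contained in a single wall.
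At such a point the Taylor polynomial of $C$ osculates the wall, so the $k$-jet lies in $E$.
As $E$ is closed, it contains all $k$-jets of $C$.
\end{proof}

\section{Cycles attached to vanishing classes}
In this section, we set up the cycles of \cite{Voi00} in the form in which we use them, and we state the main theorem.

\subsection{The family of surfaces}
Let $n$ be a sufficiently large multiple of $24$.
Let $p:S\to B$ be the variety parametrizing the smooth surfaces $Y_s\in|nL|$ in the fibers $X=X_{p(s)}$.
The vanishing cohomology
\begin{equation*}
\V_s=\ker\bigl(H^2(Y_s,\Q)\to H^4(X,\Q)\bigr)
\end{equation*}
forms a variation of Hodge structure $\V$ on $S$, polarized by the intersection form $\langle\ ,\ \rangle$.
We have $H^1(\Oc_X)=H^2(\Oc_X)=0$, so contraction with a non-zero 3-form $\Omega$ on $X$ gives an isomorphism
\begin{equation}\label{contraction}
T_{S/B,s}=H^0(Y_s,\Oc_{Y_s}(Y_s))\xrightarrow{\ \sim\ }H^0(Y_s,K_{Y_s})=\V_s^{2,0},\qquad\xi\mapsto\omega_\xi.
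\end{equation}
Let $N$ be the dimension of this space and let $\rho$ be the rank of $\V$.
By the Riemann--Roch theorem and the adjunction formula,
\begin{equation*}
N=\frac{n^3L^3}{6}+\frac{n\,c_2(X)L}{12}-1,\qquad\rho=n^3L^3+n\,c_2(X)L-2-b_2(X).
\end{equation*}
Thus $\dim S=N+2$, the integer $N$ is \textit{odd}, and $\dim\V_s^{1,1}=\rho-2N\ge3$.
Moreover $\rho\to\infty$ as $n\to\infty$.

\begin{lem}\label{big}
The period map of $\V$ is an immersion on a dense Zariski open subset of $S$, and the monodromy group of $\V$ is Zariski dense in the orthogonal group.
\end{lem}
\begin{proof}
Fix a fiber $X$ and let $Y=Y_s\subset X$.
Since $H^0(T_X)=H^0(\Omega_X^2)=0$, the sequence
\begin{equation*}
0\to H^0(\Oc_Y(Y))\to H^1(T_X(-\log Y))\to H^1(T_X)
\end{equation*}
is exact.
By the assumption on $B$, the map $T_sS\to H^1(T_X(-\log Y))$ is therefore injective.
For large $n$ we have $H^1(T_X(-Y))=0$, so $H^1(T_X(-\log Y))$ injects into $H^1(T_Y)$.
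Finally, $H^1(T_Y)\to\mathrm{Hom}(H^{2,0}(Y),H^{1,1}(Y))$ is injective for sufficiently ample $Y$, by Green's infinitesimal Torelli theorem (\cite{Gre85}, Theorem 0.1).
This proves the first assertion.

By Deligne (\cite{Del80}, Section 4.4), the monodromy group of the vanishing cohomology of $|nL|$ on $X$ is either finite or Zariski dense in the orthogonal group.
It is not finite, because the period map is not constant.
\end{proof}

We replace $S$ by the open subset in Lemma \ref{big}, and then by the \'etale double covering which trivializes $\det\V$.
We fix a small ball $U\subset S$ and identify $\V_s$ for $s\in U$ with a fixed space $V$.
The monodromy group is now Zariski dense in $G=\SO(V_\C)$.

Let $P\to S$ be the algebraic $G$-bundle of pairs $(s,\theta)$, where $\theta$ is an orientation preserving isometry from $V_\C$ to the fiber at $s$ of the de Rham bundle of $\V$.
It carries the Gauss--Manin connection, and our identification gives a horizontal section $U\to P$, $s\mapsto(s,\mathrm{id})$.
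We write $\widehat A$ for the image of a subset $A\subset U$.
A point of $S$ is \textit{Hodge generic} if its Mumford--Tate group is the generic one.
The other points form a countable union of proper analytic subsets.

\begin{lem}\label{AScor}
Let $A\subset U$ be an irreducible locally closed analytic set of positive dimension which contains a Hodge generic point.
Then the Zariski closure of $\widehat A$ has codimension $\le N+2-\dim A$ in $P$.
\end{lem}
\begin{proof}
By Theorem \ref{AS}, it suffices to show that the monodromy group is dense in $G$ on (a resolution of) every irreducible subvariety $S'\supset A$.
The connected algebraic monodromy group of a polarized variation is a normal subgroup of the derived generic Mumford--Tate group (\cite{And92}, Theorem 1).
Applied to $S$, this shows that the derived generic Mumford--Tate group is $\SO(V)$.
The variety $S'$ has the same generic Mumford--Tate group, since it contains a Hodge generic point.
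As $G$ is almost simple, the monodromy group on $S'$ is thus finite or dense.
It is not finite, since $\dim S'>0$ and the period map is an immersion.
\end{proof}

\subsection{The potential}
We choose coordinates $(b,x)$ on $U$ with $b=p(s)$ and $x=(x_1,\dots,x_N)$, and a nowhere vanishing relative 3-form $\Omega$ over $p(U)$.
By Poincar\'e duality, $V$ is the kernel of $H_2(Y_s,\Q)\to H_2(X,\Q)$.
We choose a linear lifting $V\to H_3(X,Y_s;\Q)$, $\lambda\mapsto\Gamma_\lambda$, which is flat in $s\in U$, and put
\begin{equation*}
W_\lambda(s)=\int_{\Gamma_\lambda}\Omega.
\end{equation*}
This is a holomorphic function on $U$, and we extend its definition linearly to $\lambda\in V_\C$.
By Stokes' theorem, the derivative of $W_\lambda$ along a vertical vector $\xi$ is
\begin{equation}\label{gradient}
\del_\xi W_\lambda=\langle\lambda,\omega_\xi\rangle.
\end{equation}
Since $F^1$ is the orthogonal complement of $F^2$, (\ref{contraction}) and (\ref{gradient}) show that the Noether--Lefschetz locus of $\lambda$ is a relative critical locus:
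\begin{equation*}
\NL_\lambda=\{s\in U:\lambda\in F^1_s\}=\{s\in U:\del_xW_\lambda(s)=0\}.
\end{equation*}
This description is due to Clemens and Voisin (\cite{Cle05}).
At $s\in\NL_\lambda$, the Hessian $\del_x^2W_\lambda$ is, up to sign, the matrix of the map
\begin{equation}\label{ivhs}
\overline\nabla(\lambda):T_{S/B,s}\longrightarrow\V_s^{0,2}
\end{equation}
given by the infinitesimal variation of Hodge structure.

If $\lambda$ is rational and $s\in\NL_\lambda$, we have the class $c(s,\lambda)\in\Griff(X_{p(s)})$.
A $\Q$-divisor of class $\lambda$ bounds the sum of $\Gamma_\lambda$ and a chain in $Y_s$, and $\Omega$ vanishes on $Y_s$.
Hence, for rational $a_i$ and $\lambda_i$ and for points $s_i\in\NL_{\lambda_i}$ over the same $b$, (\ref{AJ}) gives
\begin{equation}\label{relation}
\sum_ia_i\,c(s_i,\lambda_i)=0\ \Longrightarrow\ \sum_ia_iW_{\lambda_i}(s_i)=\int_\gamma\Omega_b\ \text{ for some }\gamma\in H_3(X_b,\Q).
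\end{equation}

We can now state the main theorem.
By Section \ref{families}, it implies Theorem \ref{introthm}.

\begin{thm}\label{mainthm}
Let $X=X_\Kb$.
\begin{enumerate}
\item For every $d$, there is $d'$ such that the image of $\Griff(X)\cap\Sigma_{d'}(X)$ in $A_1(X)/\Sigma_d(X)$ has infinite dimension.
\item For every $m$, we have $r_X(d)/d^m\to\infty$ as $d\to\infty$.
\end{enumerate}
\end{thm}

\section{Branching of the Noether--Lefschetz loci}
In this section, we describe $\NL_\lambda\to B$ near a suitable ramification point and deduce Theorem \ref{mainthm}.

\subsection{The local model}
Let
\begin{equation*}
\Nc=\{(\lambda,s)\in V_\C\times U:\lambda\in F^1_s\},\qquad\Pi:\Nc\to V_\C\times B,\quad(\lambda,s)\mapsto(\lambda,p(s)).
\end{equation*}
The source and the target of $\Pi$ are complex manifolds of dimension $\rho+2$.
The proof of the next proposition is postponed to Section \ref{last}.

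\begin{prop}\label{local}
There exist a point $(\lambda_1,s_1)\in\Nc$ with $\lambda_1\in V_\R\setminus\{0\}$, a neighborhood $\Lambda\subset V_\C$ of $\lambda_1$, a coordinate bidisc $\Delta$ centered at $p(s_1)$, an integer $e\ge2$, and a holomorphic family of graphs $D_\lambda:w=g_\lambda(z)$ in $\Delta$ for $\lambda\in\Lambda$, with the following properties.
\begin{enumerate}
\item A neighborhood of $(\lambda_1,s_1)$ in $\Nc$ is isomorphic, over $\Lambda\times\Delta$, to the cyclic covering
\begin{equation}\label{cover}
u^e=w-g_\lambda(z).
\end{equation}
\item If the derivative of $\lambda\mapsto g_\lambda$ at $\lambda_1$ in a direction $\mu\in V_\C$ is the zero function, then $\mu\in\C\lambda_1$.
\end{enumerate}
\end{prop}

For $\lambda\in\Lambda$, let $N_\lambda\subset\NL_\lambda$ be the open subset given by (\ref{cover}).
It is a connected smooth surface with coordinates $(z,u)$.
Let $\sigma$ be the automorphism of $N_\lambda$ which multiplies $u$ by $\exp(2\pi\sqrt{-1}/e)$.

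\begin{lem}\label{notinv}
The restriction of $W_\lambda$ to $N_\lambda$ is not invariant under $\sigma$.
\end{lem}
\begin{proof}
Take a point $s\in N_\lambda$ with $u=0$.
The tangent vector $\xi=\del/\del u$ at $s$ is vertical, so $(\del_x^2W_\lambda)\xi=0$.

We claim that $\del_xW_\lambda:U\to\C^N$ is a submersion at $s$.
By (\ref{cover}), $\Nc\to V_\C$ is a submersion at $(\lambda,s)$.
Differentiating the equation of $\Nc$, we see that the image of the differential of $\del_xW_\lambda$ contains $\del_xW_\mu(s)$ for every $\mu\in V_\C$.
These vectors fill $\C^N$ by (\ref{gradient}), which proves the claim.

It follows that the differential of $\sum_i\xi_i\,\del_{x_i}W_\lambda$ at $s$ is non-zero.
Its $x$-components vanish, because the Hessian is symmetric.
Hence the derivative along $\xi$ of $\del_bW_\lambda=(\del_zW_\lambda,\del_wW_\lambda)$ is non-zero, where the partial derivatives are taken in the coordinates $(z,w,x)$ of $U$.

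Suppose that $W_\lambda|_{N_\lambda}$ is invariant.
Then it is the pull-back of a holomorphic function $f$ on $\Delta$.
Since $\del_xW_\lambda=0$ on $N_\lambda$, comparing differentials gives $\del_bW_\lambda=(\del_bf)\circ p$ on $N_\lambda\cap\{u\neq0\}$, and so on $N_\lambda$.
The derivative of the right-hand side along $\xi$ is zero, which is a contradiction.
\end{proof}

\begin{lem}\label{branch}
If $\lambda\in\Lambda$ is rational, then $D_\lambda$ lies on a branch curve of an element of $\Griff(X_\Kb)\cap\Sigma_{nL^3}(X_\Kb)$.
\end{lem}
\begin{proof}
The surface $N_\lambda$ is an open subset of $\Hdg(S)$.
We apply Lemma \ref{hdglem} (2) to the irreducible component containing it.
This gives $q:B'\to B^\circ$, a map $h$, and a spread $(q,Z)$ of a class $\alpha\in\Griff(X_\Kb)\cap\Sigma_{nL^3}(X_\Kb)$ with $[Z_v]=c(h(v))$.
If $D_\lambda$ met $B^\circ$, then $h$ would give a local holomorphic section of $N_\lambda\to\Delta$ through a point with $u=0$, which is impossible.
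So $D_\lambda$ lies on an irreducible curve $D\subset B\setminus B^\circ$.

Suppose that $D$ is not a branch curve of $\alpha$.
Take a bidisc $O\subset\Delta$ as in Lemma \ref{criterion} around a general point of $D_\lambda$.
Over $O\setminus D$, the map $N_\lambda\to\Delta$ is a connected unramified covering, so $s$ and $\sigma s$ are joined by a path there.
This path lifts along $h$, since $h$ is surjective and $q$ is a covering.
By Lemma \ref{criterion}, $c(\sigma s,\lambda)=c(s,\lambda)$ for very general $s$ over $O$.
By (\ref{relation}), for such $s$ there is $\gamma\in H_3(X_{p(s)},\Q)$ with
\begin{equation}\label{period}
W_\lambda(\sigma s)-W_\lambda(s)=\int_\gamma\Omega_{p(s)}.
\end{equation}
There are only countably many flat sections $\gamma$ over $\Delta$, so one of them satisfies (\ref{period}) identically on $N_\lambda$.
Summing (\ref{period}) over an orbit of $\sigma$, we find that its right-hand side is zero.
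This contradicts Lemma \ref{notinv}.
\end{proof}

\subsection{Proof of the main theorem}
For $\lambda\in\Lambda_\R=\Lambda\cap V_\R$, let $j(\lambda)\in J^k$ be the $k$-jet of $D_\lambda$ at $z=0$.
By Proposition \ref{local} (2), we can fix $k$ so large that the kernel of the differential of $j$ at $\lambda_1$ lies in $\R\lambda_1$.
We shrink $\Lambda$ so that $j$ has real rank $\ge\rho-1$ on $\Lambda_\R$.

\begin{proof}[Proof of Theorem \ref{mainthm} (1)]
Let $\kappa$ be the integer attached to $d$ in Proposition \ref{upper}.
We choose $n$ so that $\rho-1>\kappa$, and put $d'=nL^3$.
Let $E\subset J^k$ be the set given by that proposition for the resulting $\Delta$ and $k$.
Since $j(\Lambda_\R)$ contains a submanifold of dimension $\rho-1$, the open set $\Lambda_\R\setminus j^{-1}(E)$ is not empty.
Rational points are dense in it, so $j$ takes infinitely many values on them.
On the other hand, finitely many algebraic curves contain only finitely many germs of graphs over $z=0$.
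By Lemma \ref{branch}, we thus have infinitely many curves which are branch curves of elements of $\Griff(X)\cap\Sigma_{d'}(X)$, but of no element of $\Sigma_d(X)$.

If the image of $\Griff(X)\cap\Sigma_{d'}(X)$ in $A_1(X)/\Sigma_d(X)$ were spanned by finitely many classes, each of these curves would be a branch curve of one of those classes.
This is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm} (2)]
Take a real affine hyperplane through $\lambda_1$ which does not contain $0$, and a ball $\Lambda_0\subset\Lambda_\R$ in it, centered at $\lambda_1$, on which $j$ is injective.
The locus $\NL_\lambda$ does not change when $\lambda$ is rescaled, so we extend the notation $N_\lambda$, $D_\lambda$ to the open cone $\R_{>0}\Lambda_0$.
Lemma \ref{notinv} remains true there.
Fix a norm on $V_\R$, and let $I_H$ be the set of primitive integral vectors of norm $\le H$ in this cone.
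Then $\#I_H\ge C_1H^\rho$ for large $H$, and the graphs $D_\lambda$ for $\lambda\in I_H$ are distinct.
Here and below, the $C_i$ are positive constants independent of $H$.

Take a ball $\Delta'\subset\Delta\setminus\bigcup_{\lambda\in I_H}D_\lambda$ and holomorphic sections $s_\lambda:\Delta'\to N_\lambda$.
We claim that the classes $c(s_\lambda(b),\lambda)$ for $\lambda\in I_H$ are linearly independent for very general $b\in\Delta'$.
Otherwise, by (\ref{relation}) and countability, there are rational numbers $a_\lambda$, not all zero, and a flat section $\gamma$ such that
\begin{equation*}
\sum_{\lambda\in I_H}a_\lambda W_\lambda(s_\lambda(b))=\int_\gamma\Omega_b
\end{equation*}
holds identically on $\Delta'$.
Fix $\lambda$ with $a_\lambda\neq0$, and continue this identity along a loop in $\Delta$ which winds once around $D_\lambda$ and not around the other graphs.
The only effect is to replace $s_\lambda$ by $\sigma s_\lambda$.
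Hence $W_\lambda\circ\sigma=W_\lambda$ on $N_\lambda$, contrary to Lemma \ref{notinv}.
This proves the claim.

It remains to bound the degrees.
On $Y=Y_{s_\lambda(b)}$, let $M$ be a line bundle of class $\lambda$.
We have $M\cdot L=0$, $M^2\ge-C_2H^2$ and $K_Y=nL|_Y$.
For $l>n$ we have $H^2(Y,M+lL)=0$ by Serre duality, and
\begin{equation*}
\chi(Y,M+lL)=\chi(\Oc_Y)+\tfrac12\bigl(M^2+l(l-n)\,nL^3\bigr).
\end{equation*}
So $M+lL$ is effective for some $l\le C_3H$.
Therefore $c(s_\lambda(b),\lambda)$ is a linear combination of curves of degree $\le C_4H$.
By Section \ref{families}, we get $r_X(d)\ge C_5d^\rho$ for large $d$.
Since $\rho\to\infty$ as $n\to\infty$, the theorem follows.
\end{proof}

\subsection{Proof of Proposition \ref{local}}\label{last}
Let $\delta$ be the determinant of (\ref{ivhs}).
It is an algebraic section of a line bundle on the total space of the Hodge bundle $F^1$ over $S$, and it is homogeneous of degree $N$ on the fibers.
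The manifold $\Nc$ is the part of this total space over $U$, and the critical locus of $\Pi$ is $\Rc=\Nc\cap\{\delta=0\}$.

For $\lambda\in V_\C$ with $\langle\lambda,\lambda\rangle\neq0$, we define Zariski closed subsets of $P$ by
\begin{equation*}
P_0(\lambda)=\{(s,\theta):\theta\lambda\in F_s^1\},\qquad P_1(\lambda)=\{(s,\theta)\in P_0(\lambda):\delta(\theta\lambda)=0\}.
\end{equation*}
The connected group $G_\lambda=\SO(\lambda^\perp)$ acts on both by $\theta\mapsto\theta g$.
The map $(s,\theta)\mapsto(s,\theta\lambda)$ makes $P_0(\lambda)$ a principal $G_\lambda$-bundle over
\begin{equation*}
Q(\lambda)=\{(s,v):v\in F^1_s,\ \langle v,v\rangle=\langle\lambda,\lambda\rangle\}.
\end{equation*}
The intersection form has rank $\rho-2N\ge3$ on $F^1_s$, so $Q(\lambda)\to S$ is a bundle of smooth irreducible quadrics of dimension $\rho-N-1$.
Hence $P_0(\lambda)$ is irreducible and has codimension $N$ in each fiber of $P\to S$.

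\smallskip
\noindent\textit{Step 1: a real critical point.}
Take a Hodge generic point $s_0\in U$.
The real $(1,1)$-classes in $\V_{s_0}\otimes\R$ form a space of dimension $\ge3$, on which $\delta$ is a complex valued polynomial, homogeneous of odd degree.
By the Borsuk--Ulam theorem, it has a zero $\lambda_0\neq0$.
Then $(\lambda_0,s_0)\in\Rc$, and $\langle\lambda_0,\lambda_0\rangle<0$ by the Hodge index theorem.

\smallskip
\noindent\textit{Step 2: dimensions at this point.}
Let $A$ be an irreducible component of $\NL_{\lambda_0}\cap p^{-1}(p(s_0))$ through $s_0$.
Then $\widehat A$ lies in the part of $P_0(\lambda_0)$ over $p(s_0)$, which has codimension $N+2$ in $P$.
By Lemma \ref{AScor}, $A$ is a point.
Thus $(\lambda_0,s_0)$ is isolated in its fiber under $\Pi$, and $\Pi$ restricts to a finite surjective map between neighborhoods of this point and of its image.
We work in these neighborhoods.

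A finite map between complex manifolds of the same dimension is generically unramified, so $\delta$ is not identically zero.
By homogeneity, it is not identically zero on any $Q(\lambda)$.
Therefore
\begin{equation}\label{codim}
P_1(\lambda)\text{ has pure codimension }N+1\text{ in }P.
\end{equation}
The horizontal lift of the fiber of $\Rc\to V_\C$ over $\lambda_0$ lies in $P_1(\lambda_0)$.
By Lemma \ref{AScor} and (\ref{codim}), this fiber has dimension $\le1$ at $s_0$.

\smallskip
\noindent\textit{Step 3: proof of (1).}
After shrinking the neighborhoods, all fibers of $\Rc\to V_\C$ have dimension $\le1$.
Let $\Rc_0$ be an irreducible component of $\Rc$ through $(\lambda_0,s_0)$.
Since $\dim\Rc_0=\rho+1$, the map $\Rc_0\to V_\C$ has fibers of pure dimension 1, and it is open by Remmert's open mapping theorem.

Call $(\lambda,s)\in\Rc_0$ \textit{good} if $s$ is Hodge generic and the branch hypersurface $\Pi(\Rc)$ is smooth and submersive over $V_\C$ at $\Pi(\lambda,s)$.
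The points which are not good lie in countably many proper analytic subsets $\Rc'\subset\Rc_0$; here we use that $s_0$ is Hodge generic, that $\Pi$ is finite and that $\Rc_0\to V_\C$ is open.
Each $\Rc'$ has dimension $\le\rho$.
So the $\lambda$ over which $\Rc'$ has a fiber of positive dimension lie in a countable union of complex submanifolds of $V_\C$ of positive codimension.
Such a union meets $V_\R$ in a set of measure zero.
Hence there is a real $\lambda_1$ close to $\lambda_0$ over which $\Rc_0$ is a non-empty curve and each $\Rc'$ is countable.
We choose a good point $(\lambda_1,s_1)$ on this curve.
Note that $\langle\lambda_1,\lambda_1\rangle\neq0$.

Near $\Pi(\lambda_1,s_1)$, the branch hypersurface has an equation $w=g_\lambda(z)$ in suitable algebraic coordinates $(z,w)$ centered at $p(s_1)$.
Over a smooth point of its branch hypersurface, a finite map between manifolds is locally a cyclic covering.
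This gives (\ref{cover}), and $e\ge2$ because $(\lambda_1,s_1)$ is a critical point.

\smallskip
\noindent\textit{Step 4: proof of (2).}
Let $s(\lambda,z)\in U$ be the point of $N_\lambda$ with coordinates $(z,0)$, and let $A$ be the curve $\{s(\lambda_1,z)\}$, which passes through $s_1$.
By (\ref{cover}), the kernel of $d\Pi$ is a line along $u=0$.
So at $s\in A$ the symmetric matrix $\del_x^2W_{\lambda_1}$ has a 1-dimensional kernel, spanned by a vector $\xi$.
In other words, the image of $\overline\nabla(\lambda_1)$ is the hyperplane in $\V_s^{0,2}$ orthogonal to $\omega_\xi$.

Let $\mu$ be as in (2).
Then the derivative $\dot s$ of $s(\lambda,z)$ at $\lambda_1$ in the direction $\mu$ is vertical.
Differentiating the identity $\del_xW_\lambda(s(\lambda,z))=0$, we obtain
\begin{equation*}
\del_xW_\mu+(\del_x^2W_{\lambda_1})\,\dot s=0.
\end{equation*}
We multiply this by $\xi$ and use (\ref{gradient}).
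This gives $\langle\mu,\omega_\xi\rangle=0$ at every point of $A$.

Let $P_2\subset P_1(\lambda_1)$ be the Zariski closed set of those $(s,\theta)$ for which the image of $\overline\nabla(\theta\lambda_1)$ and the $(0,2)$-part of $\theta\mu$ together do not span $\V_s^{0,2}$.
We have just shown that $\widehat A\subset P_2$.
By Lemma \ref{AScor} and (\ref{codim}), the Zariski closure of $\widehat A$ is an irreducible component of $P_1(\lambda_1)$, so it is stable under the connected group $G_{\lambda_1}$.
Therefore $(s_1,g)\in P_2$ for all $g\in G_{\lambda_1}$.
For the vector $\xi$ at $s_1$, this means
\begin{equation*}
\langle g\mu,\omega_\xi\rangle=0\qquad\text{for all }g\in G_{\lambda_1}.
\end{equation*}
We also have $\langle\lambda_1,\omega_\xi\rangle=0$, since $\lambda_1\in F^1_{s_1}$.
If $\mu\notin\C\lambda_1$, then $\lambda_1$ and the vectors $g\mu$ span $V_\C$, because $G_{\lambda_1}$ acts irreducibly on $\lambda_1^\perp$.
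This forces $\omega_\xi=0$, contradicting (\ref{contraction}).
Hence $\mu\in\C\lambda_1$, and Proposition \ref{local} is proved. \qed

\end{document}
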